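# LINEAR CHEMICAL DISTANCE FOR THE PLANAR GAUSSIAN FREE FIELD

Claude

*Autonomous unpublished manuscript*

We prove that when a level set of the planar metric graph Gaussian free field crosses an annulus of size $N$, its shortest crossing has length of order $N$. This removes the factor $(\log N)^{1/4}$ from the bound of Ding and Wirth. It follows that first passage sets of the continuum field, and clusters of the critical Brownian loop soup, contain rectifiable arcs.

**Contents**

0. Introduction
1. Ingredients
2. Growth of a chemical ball
3. A curve on which the field is high
4. Crossings at a fixed level
5. Rectifiable arcs in the continuum

**0. Introduction.** The chemical distance between two parts of a percolation cluster is the length of the shortest path joining them inside the cluster. In critical planar Bernoulli percolation, obstacles appear at every scale, and Aizenman and Burchard [1] showed that macroscopic crossings then have length at least $N^{1+\varepsilon}$.

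Level sets of the Gaussian free field behave differently. Let $\Lambda_r=[-r,r]^2$, and let $\phi$ be the zero-boundary free field on the metric graph of $\Lambda_N\cap\mathbb Z^2$. Its level sets cross macroscopic annuli with probability bounded away from 0 and 1. Ding and Li [8] found crossings of length at most $Ne^{(\log N)^{2/3}}$. Ding and Wirth [9] lowered this to $CN(\log N)^{1/4}$, with high probability given connectivity. To our knowledge this is the best previous bound, and it leaves open whether the distance is linear. We show that it is.

Fix $h\in\mathbb R$ and $0<\alpha<\gamma<1$. Let $D_N$ be the length of the shortest lattice path from $\Lambda_{\alpha N}$ to $\partial\Lambda_{\gamma N}$ along which $\phi>h$, with $D_N=\infty$ if there is none. Radii are rounded to integers throughout.

THEOREM 1. *We have $\liminf_N P(D_N<\infty)>0$, and*
$$\lim_{C\to\infty}\ \limsup_{N\to\infty}\ P(CN<D_N<\infty)=0 .$$

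Since $D_N\ge(\gamma-\alpha)N-2$, this determines the order of $D_N$. At low levels we obtain a quantitative statement, which also applies to the ordinary discrete field by restriction to the vertices.

THEOREM 2. *There is a constant $C$ with the following property. If $N\ge32$ is a power of $2$ and $u\ge C$, then with probability at least $1-e^{-u}$ there is a circuit in $\Lambda_{N/2}$ around $\Lambda_{N/4}$, of length at most $Cu^8N$, on which $\phi>-C\sqrt u$.*

A linear bound passes to the scaling limit. The limit of the boundary cluster of $\{\phi>-a\}$ is the first passage set $\mathbb A_{-a}$ of Aru, Lupu and Sep­úlveda [2, 3]. It has zero area, and its holes are bounded by curves of dimension $3/2$.

THEOREM 3. *For every $a>0$, the set $\mathbb A_{-a}$ almost surely contains a rectifiable arc in the interior of the domain. So does the closure of every outermost cluster of the Brownian loop soup of central charge $1$.*

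Burdzy [6] introduced the percolation dimension of a set, the infimum of the dimensions of its arcs. For the sets in Theorem 3 it equals 1 and is attained. The same question for a single Brownian path (see the open problems in [12]) is not settled here.

Our covering estimate has a parallel in Beffara's work on the dimension of SLE$_6$ [4]. One factors a hitting probability over disjoint annuli, and converts the resulting exponent into a bound on the number of squares needed to cover a random set. We apply this to the set of points which are *not surrounded by a short circuit*, and prove that it has positive codimension.

We insert this covering bound into the exploration martingale of Ding and Wirth. They compare the martingale with its quadratic variation by the Cauchy–Schwarz inequality, and their logarithm comes from summing over all vertices. We sum over surrounded squares of all sizes, and the series converges.

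This step assumes short circuits at smaller scales and loses a constant factor, so it cannot be iterated by itself. To recover the factor, we build a curve of length $O(N)$ at most of whose points the field averaged at scale $2^{-k}N$ is of order at least $k^{7/10}$. The first step is then needed only along a small part of the curve. The curve uses an observation from the work of Ding and Goswami [7] on Liouville first passage percolation: a detour of relative width $\beta$ costs $\beta^2$ in length and gains $\sqrt\beta$ in average height.

**1. Ingredients.**

1.1. *The free field.* A lattice rectangle $R$ is identified with the metric graph formed by the edges that meet its interior. We write $\partial R$ for the vertices on its sides, and $Q(z,\rho)=z+[-\rho,\rho]^2$. The free field is associated with the form $\mathcal E(f)=\int f'^2$. Equivalently, it is the discrete field interpolated along the edges by independent Brownian bridges. We use the following standard facts.

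**(F1)** If $Q=Q(z,\rho)\subset R$, then $\phi=H_Q+\phi^Q$ in $Q$, where $H_Q$ is harmonic and $\phi^Q$ is an independent zero-boundary field. Suppose that $\phi$ has zero boundary values and that the sides of $R$ are at most $4n$. The Green's function estimates in [10, 5] give the following.

- On $Q(z,\rho/2)$ we have $\operatorname{Var}H_Q\le C\log(8n/\rho)$, and the oscillation of $H_Q$ there exceeds $y$ with probability at most $Ce^{-cy^2}$.
- If $R=Q(z,2^m\rho)$, then $\operatorname{Var}H_Q(z)\ge cm-C$.
- If $Q'=Q(z',\rho')$ with $\rho\le\rho'\le2\rho$, $|z-z'|_\infty\le\rho/8$ and $Q(z,8\rho)\subset R$, then $\operatorname{Var}(H_Q(z)-H_{Q'}(z'))\le C$.

**(F2)** The Markov property holds at optional sets, such as those revealed by exploring a level set [11].

**(F3)** For nonnegative boundary values, $\phi^2/2$ is distributed as the occupation field of a loop soup of intensity $1/2$, together with an independent Poisson process of boundary excursions [11, 3]. The excursion intensity between two boundary vertices is proportional to the product of their values. The loops and excursions that stay in a subgraph form the corresponding processes of that subgraph.

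**(F4)** If $f$ vanishes on the boundary, the Cameron–Martin formula and the Cauchy–Schwarz inequality give
$$P(\phi+f\in E)\le e^{\mathcal E(f)/2}P(\phi\in E)^{1/2}.$$

**(F5)** If $X$ is Gaussian with variance $\sigma^2$, then for any filtration, Doob's inequality gives
$$P\Big(\sup_t|E[X\mid\mathcal F_t]-EX|\ge y\Big)\le2e^{-y^2/2\sigma^2}.$$

1.2. *Rings and cells.* A *ring* of $Q(z,\rho)$ is a lattice circuit in $Q(z,\rho/2)$ that surrounds the interior of $Q(z,\rho/4)$. Let $K\ge2$ be an integer and let $L$ be large. For a power of two $\rho\ge32$, consider the statement

> $\mathsf P(\rho)$: with probability at least $1/2$, the zero-boundary field in $Q(0,\rho)$ is larger than $-L$ on some ring of length at most $K\rho$.

We will choose $K$ and $L$ so that $\mathsf P(\rho)$ follows by induction on $\rho$. Until that choice is made, the constants $c$ and $C$ depend on neither $K$ nor $L$.

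Given a power of two $n=2^{k_*}$, put $r_k=2^{-k}n$ for $0\le k\le k_*$. A *cell* of generation $k$ is a set $q=z+[0,r_k)^2$ with $z\in r_k\mathbb Z^2$. We write $Q_q=Q(z,32r_k)$.

**2. Growth of a chemical ball.**

2.1. *The exploration.* Fix $\theta\in(0,1)$, on which the constants of this section may depend. The setting is as follows.

- $R$ is a rectangle with side lengths in $[\theta n,4n]$.
- $S$ is either the left side of $R$ or all of $\partial R$.
- $\phi$ has boundary value $x\ge1$ on $S$ and $0$ elsewhere.
- $T\subset R$ is a square of side at least $\theta n$, and $\nu$ is the uniform probability measure on its vertices.
- $T'$ is a rectangle, disjoint from $S$, which contains the $\theta n$-neighborhood of $T$ in the supremum norm.

For integer $t\ge0$, let $B_t$ be the closure of the set of points reached from $S$ by a path of length at most $t$ on which $\phi>0$. Let $A_t$ be the set of vertices at chemical distance exactly $t$ from $S$. Every boundary point of $B_t$ is either in $A_t$ or a zero of $\phi$. Let $\tau$ be the first time at which $A_t$ meets $T'$.

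Let $\mathcal F_t$ be generated by $B_t$ and the field on it. By (F2), $H_t=E[\phi\mid\mathcal F_t]$ equals $\phi$ on $B_t$ and is harmonic elsewhere. In particular $H_t\ge0$. Put
$$M_t=\langle\nu,H_t\rangle,\qquad V_t=\operatorname{Var}(\langle\nu,\phi\rangle\mid\mathcal F_t).$$
Let $\mu_t$ be the hitting distribution of $B_t\cup\partial R$ for Brownian motion on the metric graph started from $\nu$. Then
$$M_t=\sum_{v\in A_t}\mu_t(v)\phi(v)\qquad(t<\tau).\tag{1}$$

Let $g_t$ be the Green potential of $\nu$ with zero values on $B_t\cup\partial R$. It is nonnegative and subharmonic outside $T$. We have $\mathcal E(g_t)=V_t$, and for $s\le t$ the function $g_t$ is the orthogonal projection of $g_s$ onto the functions vanishing on $B_t$. Hence
$$\mathcal E(g_s-g_t)=V_s-V_t,\qquad V_0\le C.\tag{2}$$

PROPOSITION 1. *Assume $\mathsf P(\rho)$ for all $\rho\le n/2$. For $u\ge L$, with probability at least $1-e^{-u}$,*
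$$\sum_{t<\tau}M_t\le CK(x+u)^8\,n .$$

The proof occupies the next two subsections.

2.2. *The sealing exponent.* Call a cell $q$ of side $r$ *sealed* if $64r\le\theta n$, $Q_q\subset R$, and $\phi$ does not vanish on some ring of $Q_q$ of length at most $32Kr$. Let $U_k$ be the number of cells of generation $k$ that meet $R$ and are contained in no sealed cell.

LEMMA 1. *Under the assumption of Proposition 1, $E\,U_k\le C4^ke^{-ck/L^2}$.*

PROOF. Take $m=\lceil C_0L^2\rceil$, with $C_0$ a large constant. Consider the zero-boundary field in $Q(z,2^m\rho)$, where $32\le\rho\le n/2$. By (F1), its harmonic part in $Q(z,\rho)$ is at least $L$ throughout $Q(z,\rho/2)$ with probability at least $1/5$. By $\mathsf P(\rho)$, the field is therefore positive on a ring of $Q(z,\rho)$ of length at most $K\rho$ with probability at least $1/10$. By (F3), the occupation field of the loops contained in $Q(z,2^m\rho)$ is positive on such a ring with at least the same probability.

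The cells of generation $k$ within distance $2^{-k/2}n$ of $\partial R$ number at most $C4^k2^{-k/2}$. Take any other cell. We may assume that $k$ exceeds a constant depending on $\theta$. For $k/2+m+7\le j\le k$, let $z_j$ be the corner of its ancestor of generation $j$. Let $G_j$ be the loop event above, with $z=z_j$ and $\rho=32r_j$. The square $Q(z_j,2^{m+5}r_j)$ lies in $R$, so $G_j$ implies that this ancestor is sealed.

The event $G_j$ involves only loops in that square which meet the annulus between radii $8r_j$ and $16r_j$. If $j'\ge j+m+6$, then $G_{j'}$ involves only loops contained in $Q(z_j,2r_j)$. Thus the events $G_j$, taken at spacings $m+6$, depend on disjoint families of loops and are independent. There are at least $k/(2m+12)-2$ of them, and each has probability at least $1/10$. □

2.3. *The mass carried by a sealed cell.* Let $q$ be a sealed cell with corner $z$ and side $r$. Let $t_q$ be the first time at which it meets $A_t$, and suppose that $t_q<\tau$. Then $T$ is disjoint from $Q_q$. Define
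$$m_t(q)=\sum_{v\in A_t\cap q}\mu_t(v)\phi(v),\qquad \gamma_t(q)=\max_{\partial Q(z,4r)}g_t .$$
Let $\psi$ be harmonic between $Q(z,2r)$ and $\partial Q(z,4r)$, equal to $0$ on the first and $1$ on the second. For $w\in\partial Q(z,2r)$, let $\kappa_q(w)$ be the sum of the outgoing derivatives of $\psi$ at $w$. This is the equilibrium measure of $Q(z,2r)$ in $Q(z,4r)$, and its total mass is at most $C$.

LEMMA 2. *For $t_q\le t<\tau$, we have $m_t(q)=0$ if $t\ge t_q+32Kr$. Moreover,*
$$m_t(q)\le\gamma_t(q)\,\langle\kappa_q,H_t\rangle,\qquad \gamma_t(q)^2\le16\,\mathcal E_{z,8r}\big(g_t-g_{t+32Kr}\big),$$
*where $\mathcal E_{z,8r}$ is the energy on the edges of the closed square $Q(z,8r)$.*

PROOF. A shortest path from $S$ to $q$ meets the sealing ring. The field is therefore positive on the ring, and the ring is contained in $B_{t_q+32Kr}$. From that time on it separates $Q(z,8r)$ from $T$. This proves the first assertion, and shows that $g_{t+32Kr}=0$ on $Q(z,8r)$.

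Let $\pi(w)$ be the probability that Brownian motion from $\nu$ first enters $Q(z,2r)$ at $w$, without having been absorbed earlier. Since $H_t\ge0$, the strong Markov property gives
$$m_t(q)\le\sum_w\pi(w)H_t(w).$$
Let $g'$ be the potential of $\nu$ with zero values on $B_t\cup\partial R\cup Q(z,2r)$. By Green's identity, $\pi(w)$ is the sum of the outgoing derivatives of $g'$ at $w$. Since $g'\le g_t$, the maximum principle gives $g'\le\gamma_t(q)\psi$ in the annulus. Both functions vanish at $w$, so $\pi(w)\le\gamma_t(q)\kappa_q(w)$. This is the first inequality.

For each integer $\rho\in(4r,8r]$, the maximum principle shows that $g_t\ge\gamma_t(q)$ somewhere on $\partial Q(z,\rho)$. Also $g_t=0$ at the vertex where the path from $S$ crosses this circuit. The energy of $g_t$ along the circuit is thus at least $\gamma_t(q)^2/(64r)$. Sum over the $4r$ circuits. □

PROOF OF PROPOSITION 1. The vertices of $R$ are partitioned into the maximal sealed cells and $U_{k_*}$ remaining vertices. We bound the two contributions to (1) separately.

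*Sealed cells.* Let $q$ have generation $k$, with $Q_q\subset R$. The Gaussian variable $\langle\kappa_q,\phi\rangle$ has mean at most $Cx$. Decompose $\phi$ in $Q(z,4r_k)$. The zero-boundary part contributes the total mass of $\kappa_q$ to the variance, and the harmonic part contributes at most $C(k+1)$. By (F5) and a union bound, outside an event of probability $e^{-u}/4$,
$$\sup_t\langle\kappa_q,H_t\rangle\le C(x+u+k)\quad\text{for all such }q\text{ and }k.\tag{3}$$

There are at most $4U_{k-1}$ maximal sealed cells of generation $k$. Put $W=32Kr_k$. For these cells, consider the pairs $(t,q)$ with $t<\tau$ and $t_q\le t<t_q+W$. There are at most $4WU_{k-1}$ such pairs. The squares $Q(z,8r_k)$ have bounded overlap, so Lemma 2 and (2) give
$$\sum_{(t,q)}\gamma_t(q)^2\le C\sum_{t\ge0}(V_t-V_{t+W})\le CW .$$
By the Cauchy–Schwarz inequality and (3),
$$\sum_{(t,q)}m_t(q)\le CK(x+u+k)\,r_k\sqrt{U_{k-1}}.\tag{4}$$

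*Remaining vertices.* Let $t<\tau$ and $v\in A_t$. Then $\mu_t(v)$ is the sum of $j_{vw}=g_t(w)$ over the neighbors $w\notin B_t$. Each such edge $vw$ is unexplored at time $t$, and $g_t$ has slope $j_{vw}\le1$ on it. The next step explores an initial piece of the edge, of length $s_{vw}\in(0,1]$, on which $g_{t+1}=0$. By (2), summing over all times and all these edges,
$$\sum s_{vw}\,j_{vw}^2\le C.\tag{5}$$

Put $Z=C(x+u+k_*)$. Gaussian tail bounds for the vertex values and for the Brownian modulus of continuity show that, outside an event of probability $e^{-u}/4$, two properties hold at every vertex $v$. First, $|\phi(v)|\le Z$. Second, $\phi$ differs from $\phi(v)$ by at most $Z\sqrt{s\log(e/s)}$ at distance $s\le1$ from $v$.

Either $s_{vw}=1$, or the explored piece ends at a zero. In both cases, with $s=s_{vw}$,
$$\phi(v)\le Z\sqrt{s\log(e/s)}\le CZ\big(\sqrt{(k_*+1)s}+n^{-2}\big).$$
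Each vertex belongs to at most one $A_t$. By (5) and the Cauchy–Schwarz inequality, the remaining vertices contribute at most
$$C(x+u+k_*)^{3/2}\sqrt{U_{k_*}}+C(x+u+k_*).\tag{6}$$

*Summation.* Combining (4) and (6),
$$\sum_{t<\tau}M_t\le CKn\Big(x+u+\sum_{k=0}^{k_*}(x+u+k)^{3/2}\sqrt{4^{-k}U_k}\Big).$$
We always have $4^{-k}U_k\le C$. Let $k_1=C_1u^3$ with $C_1$ large, and recall that $u\ge L$. By Lemma 1 and Markov's inequality, outside an event of probability $e^{-u}/4$ we have $4^{-k}U_k\le e^{-ck/L^2}$ for every $k>k_1$, after decreasing $c$. Splitting the sum at $k_1$ bounds the bracket by $C(x+u)^8$. □

2.4. *Paths at low levels.* Suppose now that $S$ is the left side of $R$. Let $\Lambda\supset R$ be a square whose boundary contains $S$.

LEMMA 3. *With probability at least $1-2e^{-cx^2}$, the zero-boundary field in $\Lambda$ is larger than $-x$ on a path in $R$ from $S$ to $T'$. Under the assumptions of Proposition 1, such a path of length at most $CK(x+u)^8n$ exists with probability at least $1-2e^{-cx^2}-e^{-u}$.*

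PROOF. First consider the field in $R$ from Section 2.1. A random walk estimate gives $M_0\ge cx$. By (F5) and (2), $\inf_tM_t\ge M_0/2$ with probability at least $1-2e^{-cx^2}$. On this event $\tau<\infty$, since otherwise $M_t$ eventually vanishes by (1). Moreover $\tau\le2M_0^{-1}\sum_{t<\tau}M_t$, to which Proposition 1 applies.

By (F3), the field in $\Lambda$ with constant boundary value $x$ can be coupled to dominate the field in $R$ in absolute value. It then has no zero on the path just found. As the path starts on $\partial\Lambda$, the field is positive along it. Subtract $x$. □

COROLLARY 1. *Assume $\mathsf P(\rho)$ for all $\rho\le n/2$, where $n\ge32$. For $u\ge L$, with probability at least $1-e^{-u}$, the zero-boundary field in $Q(0,n)$ is larger than $-C\sqrt u$ on a ring of length at most $CKu^8n$.*

PROOF. Apply Lemma 3 with $\theta=1/16$, $x=C\sqrt u$, $u+3$ in place of $u$, and
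$$R=[-n,n]\times[n/4,n/2],\qquad T=[3n/4,7n/8]\times[5n/16,7n/16].$$
Take $T'$ to be the $n/16$-neighborhood of $T$. The path crosses $[-n/2,n/2]\times[n/4,n/2]$ lengthwise. Together with the crossings in the three rotated strips, it contains a ring. □

**3. A curve on which the field is high.** In this section $n\ge2^{10}$ is a power of two, and $\phi$ is the zero-boundary field in $\Lambda_n$. For a cell $q$ of generation $k\ge10$ meeting $\Lambda_{n/2}$, with corner $z$, define its *height* by $Y_q=H_{Q_q}(z)$.

3.1. *Construction of the curve.* Start with the boundary of $\Lambda_{3n/8}$, cut into 1024 segments of length $\ell_0=3n/1024$. Put
$$\beta_j=(j+1)^{-3/5},\qquad w_j=\beta_j\ell_j,\qquad \ell_{j+1}=\ell_j\sqrt{1+\beta_j^2}\,/32 .$$
Let $J$ be the first index for which $w_J<2$.

Let $I$ be a segment of stage $j<J$. Choose orthonormal coordinates $(y_1,y_2)$ in which $I=[0,\ell_j]\times\{0\}$, and write $I(s)=[-s,\ell_j+s]\times[-s,s]$. Let $\chi_I$ take values in $[0,1]$, equal $1$ on $I(2w_j)$, vanish outside $I(3w_j)$, and be $1/w_j$-Lipschitz. Define, on the vertices and then linearly along edges,
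$$f_I=\frac{y_2}{w_j}\,\chi_I,\qquad a_I=\mathcal E(f_I)^{-1/2},\qquad \xi_I=a_I\,\mathcal E(\phi,f_I).$$
Then $|f_I|\le3$ and $c\sqrt{\beta_j}\le a_I\le C\sqrt{\beta_j}$. For a fixed segment $I$, the variable $\xi_I$ is standard normal.

Let $\sigma_I$ be the sign of $\xi_I$. Replace $I$ by the two-piece polygonal line with the same endpoints and apex $(\ell_j/2,\sigma_Iw_j/2)$. Cut this line into 32 equal segments, the *children* of $I$.

Let $\Gamma$ be the closed polygon of stage $J$. Since $\sum\beta_j^2<\infty$, its length is deterministic and at most $Cn$, and $\ell_j$ is comparable to $32^{-j}n$. We also have $w_{j+1}\le w_j/16$. This has two consequences.

(i) All descendants of a child of $I$ lie within distance $w_j/30$ of that child. The curve $\Gamma$ stays within $n/500$ of the initial square and winds once around the origin.

(ii) If $I'$ is a strict descendant of $I$ of stage less than $J$, then $f_{I'}$ is supported in $I(w_j)$. There $f_I$ is discrete harmonic, since it is affine on $I(2w_j)$. Hence $\mathcal E(f_I,f_{I'})=0$.

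3.2. *The height of a typical point.*

LEMMA 4. *Let $p$ be sampled from normalized arclength on $\Gamma$, and let $q$ be the cell of generation $k\ge10$ containing $p$. If $L$ is large enough, then*
$$P\big(L+Y_q<2(L+k)^{3/5}\big)\le e^{-c(L+k)^{2/5}}.$$

PROOF. The point $p$ is specified by an initial segment, uniform digits $d_j\in\{1,\dots,32\}$ selecting the successive children, and a uniform position in the last segment. These choices are independent of each other and of $\phi$. Let $I_j$ be the segment of stage $j$ along this branch, and abbreviate $f_j,a_j,\xi_j,\sigma_j$ accordingly. Let $Y(f)$ be the value at the corner $z$ of $q$ of the harmonic extension of $f$ from $\partial Q_q$.

Fix the choices above and a possible sequence of signs along the branch. The segments $I_j$ and the functional $Y$ are then deterministic, and by (ii) the corresponding $\xi_j$ are independent standard normals. The construction produces this sign sequence exactly when these normals have the prescribed signs. Summing over sign sequences shows that the actual $\xi_j$ are independent standard normals, independent of the choices. It also shows that, given the choices and the $\xi_j$, the height $Y_q=Y(\phi)$ is Gaussian with mean
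$$\sum_{j<J}a_j\,\xi_j\,Y(f_j)\tag{7}$$
and variance at most $Ck$. We divide the indices into three classes.

If $w_j\ge1000r_k$, then $Q_q\subset I_j(w_j)$, so $Y(f_j)=f_j(z)$. On child number $d$, the quantity $\sigma_jy_2/w_j$ is at least
$$b(d)=\big(\min(d,33-d)-1\big)/32 .$$
By (i), the corresponding term of (7) is at least $a_j|\xi_j|\,(b(d_j)-1/20)$. The mean of $b(d_j)-1/20$ is larger than $1/6$. This class includes all $j\le k/6-C$.

If $\ell_j\le r_k$, then $f_j$ is supported in the interior of $Q_q$, and the term vanishes.

There are at most $C\log(k+2)$ other indices. For each, the term is at least $-3a_j|\xi_j|$.

The coefficient $a_j$ is determined by the preceding stages, while $(\xi_j,d_j)$ is independent of them. Thus the lower bounds just obtained are conditionally sub-Gaussian with bounded constants. At most $Ck$ of them are nonzero, and their conditional means sum to at least
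$$c\sum_{j\le k/6-C}(j+1)^{-3/10}-C\log(k+2)\ge ck^{7/10}-C .$$
Including the remaining Gaussian fluctuation, we obtain for all $\lambda>0$
$$E\,e^{-\lambda Y_q}\le\exp\big(-\lambda(ck^{7/10}-C)+C\lambda^2k\big).$$
For large $L$, the quantity $L+ck^{7/10}-C-2(L+k)^{3/5}$ is at least $c'(L+k)^{7/10}$. Chernoff's bound completes the proof. □

3.3. *Conclusion.*

PROPOSITION 2. *There are constants $K$ and $L$ such that $\mathsf P(n)$ holds for every power of two $n\ge32$.*

PROOF. If $n<2^{10}$ and $L$ is large, then $\phi>-L$ everywhere with probability at least $1/2$, and there is a ring of length $2n$. So let $n\ge2^{10}$, and assume $\mathsf P(\rho)$ for $\rho<n$.

Let $\mathcal G$ be the event that the following hold for every cell $q$ meeting $\Lambda_{n/2}$, of every generation $k\in[10,k_*]$. Here $\Delta_k=C_2\sqrt{k+L}$.

(a) The oscillation of $H_{Q_q}$ on $Q(z,16r_k)$ is at most $\Delta_k$.

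(b) The height $Y_q$ differs by at most $\Delta_k$ from those of its neighbors, and from that of its parent if $k>10$. If $k=10$, then $|Y_q|\le\Delta_k$.

(c) We have $\phi^{Q_q}>-\Delta_k$ on a ring of $Q_q$ of length at most $C_2K(k+L)^8r_k$. If $k=k_*$, this inequality holds on all of $Q_q$.

Use (F1), and Corollary 1 with $u=3(k+L)$. If $C_2$ is a large absolute constant, each requirement fails with probability at most $Ce^{-3(k+L)}$. There are at most $C4^k$ cells of generation $k$, so $P(\mathcal G)\ge3/4$ for large $L$. No independence between $\mathcal G$ and $\Gamma$ will be needed.

Call a cell of generation $k$ *low* if $L+Y_q<(L+k)^{3/5}$. On $\mathcal G$, no cell of generation 10 is low. For each point of $\Gamma$, select the first low cell containing it. If there is none, select the cell of generation $k_*$ containing it.

The parent of a selected low cell is not low. On the ring given by (c), we therefore have
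$$L+\phi>(L+k-1)^{3/5}-3\Delta_k>0,$$
provided $L$ is large. For a selected cell that is not low, the same inequality holds on the boundary of $Q(z,8)$, a ring of length 64. There are at most $Cn$ cells of this second kind, so their rings have total length at most $C_3n$, with $C_3$ absolute.

If $q$ is a selected low cell of generation $k$, then $\Gamma$ has arclength at least $r_k$ in the union of $q$ and its eight neighbors. By (b), all nine cells satisfy $L+Y<2(L+k)^{3/5}$. Let $n_k$ be the number of selected low cells of generation $k$. Lemma 4 gives
$$E[n_kr_k;\,\mathcal G]\le Cn\,e^{-c(L+k)^{2/5}} .$$
Restricted to $\mathcal G$, the expected total length of their rings, over all generations, is thus at most
$$CKn\sum_{k\ge10}(k+L)^8e^{-c(L+k)^{2/5}} .$$
Fix $L$ so large that this is at most $Kn/8$, a choice which does not depend on $K$. Then fix $K\ge2C_3$. By Markov's inequality, with probability at least $1/2$ the event $\mathcal G$ holds and all the chosen rings together have length at most $Kn$.

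These rings and their interiors lie in the annulus between $\Lambda_{n/4}$ and $\partial\Lambda_{n/2}$, and their interiors cover $\Gamma$. A dual path across that annulus meets $\Gamma$, so it must cross one of the rings. By planar duality, their union contains a ring of $\Lambda_n$. This proves $\mathsf P(n)$. □

Theorem 2 follows from Proposition 2 and Corollary 1. From now on $K$ and $L$ are absolute constants, and Proposition 1 and Lemma 3 hold unconditionally.

**4. Crossings at a fixed level.** We write $A\leftrightarrow B$ for connection in the level set under consideration. Constants may now depend on the fixed radii and on $h$.

4.1. *Paths from the boundary.*

LEMMA 5. *Fix $x\ge1$ and $0<\alpha_0<\alpha<1$. Give the field in $\Lambda_N$ boundary value $x$. Let $\tau$ be the chemical distance from $\partial\Lambda_N$ to $\Lambda_{\alpha N}$ in its positive set. Then*
$$\lim_{C\to\infty}\limsup_NP\big(\partial\Lambda_N\leftrightarrow\Lambda_{\alpha_0N},\ \tau>CN\big)=0 .$$

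PROOF. Use the exploration of Section 2.1, with $S=\partial\Lambda_N$, $T=\Lambda_{\alpha_0N}$ and $T'=\Lambda_{\alpha N}$.

Suppose that $t<\tau$ and that the exploration eventually reaches $T$. The function $g_t$ dominates the Green potential of $\nu$ in $T'$. Hence $g_t\ge c$ within distance $(\alpha-\alpha_0)N/2$ of $T$. It follows that $g_t-g_\infty\ge c$ on a path of diameter at least $cN$. This difference vanishes on $\partial\Lambda_N$. Summing its energy along the rows or columns met by the path gives, by (2),
$$V_t-V_\infty\ge c_1>0.$$

By (F2), $e^{-M_t+V_t/2}=E[e^{-\langle\nu,\phi\rangle}\mid\mathcal F_t]$ is a martingale. Let $\sigma$ be the first time $t<\tau$ with $M_t\le\eta$. Since $M_\infty\ge0$, on $\{\sigma<\infty\}$ we get
$$e^{-\eta}\le E\big[e^{-(V_\sigma-V_\infty)/2}\mid\mathcal F_\sigma\big]\le1-(1-e^{-c_1/2})\,P(S\leftrightarrow T\mid\mathcal F_\sigma).$$
Thus $P(\sigma<\infty,\ S\leftrightarrow T)\le C\eta$. If $\sigma=\infty$, then $\tau\le\eta^{-1}\sum_{t<\tau}M_t$. Apply Proposition 1, with $\eta$ small and $u$ large. □

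4.2. *Crossings of an annulus.* We return to the zero-boundary field and the set $\{\phi>h\}$.

LEMMA 6. *If $0<\alpha_0<\alpha<\gamma<\gamma_0<1$, then*
$$\lim_{C\to\infty}\limsup_NP\big(\Lambda_{\alpha_0N}\leftrightarrow\partial\Lambda_{\gamma_0N},\ D_N>CN\big)=0 .$$

PROOF. Fix $\varepsilon>0$ and put $\gamma_1=(\gamma+\gamma_0)/2$. Apply Lemma 3 to $[-N,N]\times[\gamma_1N,\gamma_0N]$ and its rotations, with targets near the far ends. For a large fixed $x\ge|h|+1$, with probability at least $1-\varepsilon$, the set $\{\phi>-x\}$ contains a circuit between radii $\gamma_1N$ and $\gamma_0N$. This circuit is connected to $\partial\Lambda_N$ outside the interior of $\Lambda_{\gamma_1N}$.

Choose $f\ge-h$ with bounded energy, equal to $-h$ on $\Lambda_{\gamma N}$ and to $x$ outside the interior of $\Lambda_{\gamma_1N}$. Suppose that the event in the lemma occurs and that the circuit exists. Then $\{\phi+f>0\}$ connects $\partial\Lambda_N$ to $\Lambda_{\alpha_0N}$. Every path in this set from $\partial\Lambda_N$ to $\Lambda_{\alpha N}$ has length more than $CN$, because $\phi+f=\phi-h$ on $\Lambda_{\gamma N}$.

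The field $\phi+f$ differs from $\phi+x$ by a function of bounded energy that vanishes on the boundary. By (F4) and Lemma 5, the probability of this occurrence tends to zero as $C\to\infty$. Finally let $\varepsilon\to0$. □

It remains to show that a crossing usually extends a little at both ends.

LEMMA 7. *Let $E_\delta$ be the event that $D_N<\infty$ but $\Lambda_{(\alpha-\delta)N}\not\leftrightarrow\partial\Lambda_{(\gamma+\delta)N}$. Then $\lim_{\delta\to0}\limsup_NP(E_\delta)=0$.*

PROOF. By (F4) we may assume $h=0$. Fix a small $\omega>0$, and let $\delta<\min(\omega,\alpha/4)$. Write $E_\delta(s)$ for the translate of the event by a lattice vector $s\in\Lambda_{\omega N}$.

Decompose $\phi$ in $s+\Lambda_{(\gamma+3\omega)N}$. Multiply its harmonic part by a cutoff equal to 1 on $s+\Lambda_{(\gamma+\omega)N}$ and to 0 outside $s+\Lambda_{(\gamma+2\omega)N}$. By the usual interior estimates, the energy of this product is tight, uniformly in $s$ and $N$. The probability of $E_\delta(s)$ for the zero-boundary part does not depend on $s$. Applying (F4) conditionally, in both directions, reduces the lemma to showing that the average of $P(E_\delta(s))$ over $s$ tends to zero.

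Let $\mathcal N$ be the number of sign clusters crossing the annulus between radii $(\alpha+\omega)N$ and $(\gamma-\omega)N$. We claim that $E\mathcal N\le C$. Lemma 3 and (F4) show that, with probability at least $c$, this annulus contains both a positive and a negative circuit around its hole. Hence $P(\mathcal N\ge1)\le1-c$. Now reveal the clusters of the vertices on its inner boundary one at a time. After each step, the unrevealed field has zero boundary values. By (F3), the conditional probability of a further crossing is at most $1-c$. So $\mathcal N$ has a geometric tail, which proves the claim.

On $E_\delta(s)$, one of these clusters $\mathcal C$ satisfies
$$\max_{v\in\mathcal C}|v-s|_\infty\in[\gamma N,(\gamma+\delta)N)\quad\text{or}\quad \min_{v\in\mathcal C}|v-s|_\infty\in((\alpha-\delta)N,\alpha N].$$
For fixed $\mathcal C$, the first condition confines $s$ to four strips of width $\delta N+1$. Under the second, move $s$ diagonally toward the quadrant containing a nearest point of $\mathcal C$. After $i$ steps, for any $i\in[\delta N,(\alpha-\delta)N]$, the condition fails. Consequently, for each of the four diagonal directions, such points occupy at most $\delta N+1$ of any $\alpha N/2$ consecutive positions on a diagonal.

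The proportion of admissible $s$ is therefore at most $C(\delta+1/N)$. The average of $P(E_\delta(s))$ is at most $C(\delta+1/N)E\mathcal N$. □

PROOF OF THEOREM 1. Apply Lemma 3 to a horizontal strip through the origin. For a large fixed $x$, the set $\{\phi>-x\}$ joins $\partial\Lambda_N$ to $\Lambda_{\alpha N}$ with probability at least $1/2$. A shift by $x+h$ on $\Lambda_{\gamma N}$, together with (F4), gives the first assertion.

For the second, choose $\delta$ by Lemma 7, and apply Lemma 6 with $\alpha_0=\alpha-\delta$ and $\gamma_0=\gamma+\delta$. □

**5. Rectifiable arcs in the continuum.** We use three results of Aru, Lupu and Sepúlveda.

- The boundary cluster of $\{\phi\ge-a\}$, rescaled, converges in law to $\mathbb A_{-a}$ for the Hausdorff distance, with matching normalizations of the fields [3].
- The set $\mathbb A_{-a}$ is a measurable, conformally covariant function of the continuum field, increasing in $a$. For large $b$ it contains the two-valued set $\mathbb A_{-a,b}$. In each hole of that set with label $b$, it continues as a conditionally independent first passage set of level $-(a+b)$ [2].
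- Given its outer boundary, the closure of an outermost cluster of the critical loop soup is a first passage set of a fixed negative level in the enclosed domain [3].

PROOF OF THEOREM 3. Apply Lemma 3 to a horizontal strip through the origin, with $x$ and $u$ large and fixed. With probability at least $1/2$, the boundary cluster of $\{\phi>-x\}$ contains a path in $\Lambda_{N/2}$ of diameter at least $N/4$ and length at most $CN$. After rescaling, this property is closed under Hausdorff limits, by the Arzelà–Ascoli theorem. So $\mathbb A_{-x}$ contains an interior rectifiable arc with probability at least $1/2$. Conformal maps preserve such arcs, so this holds in every proper simply connected domain.

Given $a>0$, choose $b\ge x$ large. With positive probability $\mathbb A_{-a,b}$ has a hole with label $b$. Hence $\mathbb A_{-a}$ contains an interior rectifiable arc with positive probability.

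In the unit disk, this event is invariant under conformal automorphisms. The field is mixing under the iterates of a hyperbolic automorphism: it is Gaussian, and the covariance between a compactly supported test function and the iterated image of another tends to zero. The event therefore has probability 1. The assertion about loop soup clusters follows from the third result above. □

REMARK. The free field enters the argument in two different ways. Section 3 needs Gaussian fluctuations at all scales. Section 2 needs the field to vanish exactly where the exploration stops, which gives identity (1). We know no substitute for (1) for the trace of a single Brownian motion.
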